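\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\vep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Commuting homeomorphisms realize all free actions]{Commuting homeomorphisms of manifolds realize \\ all free measure preserving actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

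\begin{document}

\keywords{Realization problem; Universal action; Amenable group; Metric mean dimension.}
\subjclass[2020]{Primary: 37A15, 37C85. Secondary: 37A35, 37B40.}

\begin{abstract}
We prove that every free probability preserving action of $\Z^k$, of finite or infinite entropy, is isomorphic to an action by volume preserving homeomorphisms of any given compact connected manifold of dimension at least three. Up to topological conjugacy, one action on the manifold serves for all of them. The same holds for every countable left-orderable amenable group. We also characterize the amenable groups for which such a theorem holds on some sphere, and obtain $\Z^k$-actions on manifolds with full upper metric mean dimension.
\end{abstract}

\maketitle

\section{Introduction}

The realization problem of ergodic theory asks which abstract measure preserving systems occur on a compact manifold with the volume as invariant measure. For a single homeomorphism the answer is known. D. Lind and J.-P. Thouvenot showed in \cite{LT} that every aperiodic ergodic transformation of finite entropy is isomorphic to an area preserving homeomorphism of the two-torus. They found it among the fully supported invariant measures of a hyperbolic automorphism, and then changed coordinates by the Oxtoby--Ulam theorem \cite{OU}. After further work by A. Quas and T. Soo \cite{QS}, N. Chandgotia and T. Meyerovitch \cite{CM} removed the restriction on the entropy, on manifolds of any dimension greater than one.
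\smallskip

For $k\geqslant 2$ commuting transformations there is no smooth system from which to start. A $\Z^k$-action by Lipschitz maps of a compact manifold has zero entropy, and A. Katok and J.-P. Thouvenot \cite{KT} found finer obstructions to smooth realization among actions of zero entropy. The universality criterion of \cite{CM} does apply to $\Z^k$-actions, but it requires an action with a form of specification, and the examples given there on manifolds are $\Z$-actions. As far as we know, it has been an open problem whether the theorem of Lind and Thouvenot extends to $\Z^2$, even for a Bernoulli shift and with a free choice of the manifold. In this work we extend it to every $\Z^k$, and to many other amenable groups, on all compact connected manifolds of dimension at least three.
\smallskip

Our perturbations resemble those of M. Carvalho, F. Rodrigues and P. Varandas \cite{CRV}. K. Yano \cite{Yano} had proved that generic homeomorphisms have infinite entropy by inserting a pseudo-horseshoe in the return map near a periodic point. To obtain full metric mean dimension, the authors of \cite{CRV} perturb at every point of the orbit instead. Their perturbations have disjoint supports, and are written in \emph{coherent} charts, so that what is built at one point fits what is built at the next. In this way all itineraries over a large alphabet are realized, at a $C^0$ cost which is fixed before the number of itineraries is chosen. A conservative version of their theorem is in \cite{LR}.
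\smallskip

We perturb along finite pieces of the orbit of a group. Two difficulties arise. A perturbation of the generators usually destroys the relations between them, so we perturb only by conjugation. The conjugacy is supported on thin disjoint tubes, one for each point of the piece of orbit, and may be far from the identity. The charts of the tubes are coherent, however, so the conjugacy almost commutes with the action. This lets us join given pieces of orbit in all possible patterns, at a cost independent of the number and size of the patterns (Section~\ref{sec:perturbation}). The second difficulty is that a conjugation creates no entropy, so there is no robust horseshoe to feed into a Baire argument. We therefore repeat the construction, using the patterns of one stage as the alphabet of the next, and pass to the limit.
\smallskip

Limits of conjugates go back to D. Anosov and A. Katok \cite{AK}. That a $C^0$ limit of conjugates of a zero entropy map may have positive entropy is the basis of the example of M. Rees \cite{Rees}. Her technique was developed by F. B\'eguin, S. Crovisier and F. Le Roux \cite{BCL} to realize measurable extensions of a given homeomorphism, and our construction owes much to it. Here, though, the initial action does not survive as a measurable factor. The measurable part of the argument is a form of cutting and stacking, which was used in \cite{AOW} to model flows on open surfaces.

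\section{Universal actions and metric mean dimension}\label{sec:definitions}

Throughout, $\Gamma$ is a countably infinite group with identity $e$, and $(X,d)$ is a compact connected topological manifold of dimension $m$, possibly with boundary. Actions on topological spaces are by homeomorphisms. A point is \emph{free} if its stabilizer is trivial, and an action is \emph{topologically free} if the fixed set of each $g\neq e$ has empty interior. A \emph{free measure preserving action} is a measure preserving Borel action on a standard probability space $(Y,\nu)$ for which almost every point is free. We discard a null set and assume that all points are free. Since $\Gamma$ is infinite, $\nu$ has no atoms.

A Borel probability measure on $X$ is \emph{good} if it has no atoms, has full support and vanishes on $\partial X$. A normalized Riemannian volume is an example.

\begin{definition}
An action $T$ of $\Gamma$ on $X$ is \emph{fully universal} if every free measure preserving action of $\Gamma$ is isomorphic to $(X,\mu,T)$ for some good $T$-invariant measure $\mu$.
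\end{definition}

Neither ergodicity nor a bound on the entropy is assumed in this definition.

For an action $T$ of $\Z^k$, let $s(T,n,\vep)$ be the largest cardinality of a set whose points are more than $\vep$ apart in the metric $\max_{g\in\{0,\dots,n-1\}^k} d(T_gx,T_gy)$. The \emph{upper metric mean dimension} (cf. \cite{LW}) is
$$\overline{\mathrm{mdim}_M}\,(X,T,d)=\limsup_{\vep\to0}\frac{h(T,\vep)}{|\log\vep|},\qquad\text{where}\quad h(T,\vep)=\limsup_{n\to\infty}\frac{\log s(T,n,\vep)}{n^k}.$$
If $d$ is Riemannian, then $s(T,n,\vep)\leqslant (C\vep^{-m})^{n^k}$ for small $\vep$, so this number is at most $m$.

We will use two classical theorems on compact connected manifolds. Both are also presented in \cite{AP}.
\begin{enumerate}
\item (Oxtoby--Ulam \cite{OU}.) If $\mu$ and $\lambda$ are good measures on $X$, then $f_*\mu=\lambda$ for some homeomorphism $f$ of $X$.
\smallskip
\item (Brown \cite{Brown}.) There is a continuous map $\kappa$ from the closed unit ball of $\R^m$ onto $X$ which sends the open ball homeomorphically onto an open dense subset of $X\setminus\partial X$, and sends the boundary sphere onto the complement of that subset in $X$.
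\end{enumerate}

\section{Main results}

A group is \emph{left-orderable} if it has a total order invariant under left multiplication. Amenable examples include $\Z^k$, $\mathbb Q$, the torsion-free nilpotent groups, $\Z\wr\Z$ and the Baumslag--Solitar groups $BS(1,n)$.

\begin{maintheorem}\label{thm:A}
Let $\Gamma$ be a countably infinite left-orderable amenable group, for instance $\Z^k$, and let $X$ be a compact connected manifold of dimension at least three. Then $\Gamma$ has a fully universal action on $X$. Consequently, given a good measure $\lambda$ on $X$, every free measure preserving action of $\Gamma$ is isomorphic to an action on $(X,\lambda)$ by $\lambda$-preserving homeomorphisms.
\end{maintheorem}

The dimension does not depend on the group. For example, for each $k$ there are $k$ commuting volume preserving homeomorphisms of $\mathbb S^3$ which generate a Bernoulli $\Z^k$-action with any prescribed entropy in $(0,+\infty]$. When $k\geqslant2$ they cannot all be Lipschitz, since that would give $\log s(T,n,\vep)=O(n)$. The theorem fails in dimension one, where length preserving homeomorphisms are isometries. Our method does not reach surfaces, and we leave that case open for $k\geqslant 2$.

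Some hypothesis on $\Gamma$ is unavoidable, because the group must at least act on the manifold. The next result shows that, on spheres of unrestricted dimension, the existence of a topologically free action is the only obstruction. It allows torsion.

\begin{maintheorem}\label{thm:B}
For a countably infinite amenable group $\Gamma$, the following are equivalent:
\begin{itemize}
\item[(i)] $\Gamma$ has a topologically free action on $\R^D$ for some $D\geqslant1$;
\item[(ii)] some free measure preserving action of $\Gamma$ is isomorphic to an action by volume preserving homeomorphisms of a sphere;
\item[(iii)] $\Gamma$ has a fully universal action on a sphere.
\end{itemize}
If \emph{(i)} holds, then $\Gamma$ has a fully universal action on $\mathbb S^m$ for every $m\geqslant 2D+1$.
\end{maintheorem}

Condition (i) holds for every subgroup of $\mathrm{GL}_D(\R)$. An ergodic action of $\Z^k$ on a non-atomic space is a free action of an infinite quotient of $\Z^k$, and this quotient is linear. So every such action, free or not, is realized by volume preserving homeomorphisms of some sphere.

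Lastly, we obtain commuting homeomorphisms with the maximal complexity found in \cite{CRV} for one homeomorphism.

\begin{maintheorem}\label{thm:C}
Let $(X,d)$ be a closed connected Riemannian manifold of dimension at least three, and let $T$ be a fully universal action of $\Z^k$ on $X$. For $f$ in a $C^0$-residual subset of $\mathrm{Homeo}(X)$,
$$\overline{\mathrm{mdim}_M}\,(X,fTf^{-1},d)=\dim X.$$
\end{maintheorem}

\section{Cylindrical actions}\label{sec:cylindrical}

In this section we describe the actions whose conjugates will converge to a universal one.

\begin{definition}
An action $R$ of $\Gamma$ on $X$, with $m\geqslant3$, is \emph{cylindrical} if there are an open dense set $U\subset X\setminus\partial X$, identified with $\R^{m-1}\times(0,1)$, a point $o\in X\setminus U$, an action $A$ of $\Gamma$ on $\R^{m-1}$ and an $A$-invariant residual set $\Omega\subset\R^{m-1}$ of free points such that:
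\begin{itemize}
\item[(C1)] $R_g(x,t)=(A_gx,t)$ on $U$.
\item[(C2)] With the convention $(x,1)=o$, the curves $t\in(0,1]\mapsto(x,t)\in X$, for $x\in\R^{m-1}$, have a common modulus of continuity.
\item[(C3)] For every finite set $Z\subset\R^{m-1}$, any two points of $\Omega\setminus Z$ are joined by a path of free points which avoids $Z$.
\end{itemize}
\end{definition}

By (C2), the map $\R^{m-1}\times(0,1]\to X$ is continuous, and the diameter of the \emph{cap}
$$X_b=\big(\R^{m-1}\times[b,1)\big)\cup\{o\}$$
tends to zero as $b\to1$.

\begin{lemma}\label{le:diagonal}
Let $a$ be a topologically free action of $\Gamma$ on $\R^D$, and let $m\geqslant 2D+1$. Then the action
$$A_g(x_1,x_2,x_3)=(a_gx_1,a_gx_2,x_3)\quad\text{on}\quad\R^D\times\R^D\times\R^{m-1-2D}$$
has an invariant residual set $\Omega$ of free points satisfying \emph{(C3)}.
\end{lemma}

\begin{proof}
The set $W$ of free points of $a$ is invariant and residual. Put $\Omega=W\times W\times\R^{m-1-2D}$, and note that a point is free for $A$ as soon as $x_1\in W$ or $x_2\in W$. Let $p,q\in\Omega\setminus Z$. Choose $p_1'\in W$ close to $p_1$ which is not the first component of a point of $Z$, and $q_2'\in W$ close to $q_2$ which is not the second component of a point of $Z$. The polygonal path with vertices
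$$p,\quad(p_1',p_2,p_3),\quad(p_1',q_2',q_3),\quad(q_1,q_2',q_3),\quad q$$
consists of free points. Its first and last segments avoid $Z$ because they are short. The other two avoid $Z$ by the choice of $p_1'$ and $q_2'$.
\end{proof}

\begin{lemma}\label{le:sphere}
If $\Gamma$ has a topologically free action on $\R^D$, then it has a cylindrical action on $\mathbb S^m$ for every $m\geqslant 2D+1$.
\end{lemma}

\begin{proof}
Take $A$ from Lemma~\ref{le:diagonal}, and view $\mathbb S^m=U\cup\{o\}$ as the one-point compactification of $U$. The action given by (C1) extends to $\mathbb S^m$. The map $(\R^{m-1}\cup\{\infty\})\times[0,1]\to\mathbb S^m$ which collapses the complement of $U$ to $o$ is continuous on a compact space, and this gives (C2).
\end{proof}

\begin{lemma}\label{le:orderable}
If $\Gamma$ is left-orderable and $m\geqslant3$, then $\Gamma$ has a cylindrical action on $X$.
\end{lemma}

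\begin{proof}
We first recall the usual way of turning an order into an action. Choose numbers $l_g>0$ with $\sum_g l_g=1$ and let $J_g=\big(\sum_{h<g}l_h,\ \sum_{h\leqslant g}l_h\big)$. These intervals are disjoint and ordered like $\Gamma$, and their union is dense in $[0,1]$. Let $a_g$ map each $J_h$ onto $J_{gh}$ by an increasing affine map. Being an increasing bijection of a dense set, $a_g$ extends to a homeomorphism of $[0,1]$. Extend it to $\R$ so that it commutes with the integer translations. The resulting action is topologically free, and $|a_gx-x|\leqslant1$. Lemma~\ref{le:diagonal}, with $D=1$, gives an action $A$ on $\R^{m-1}$ which satisfies (C3) and $|A_gx-x|\leqslant 2$.

Identify $\R^{m-1}\times(0,1)$ with the open unit ball of $\R^m$ by
$$(x,t)\mapsto\big(\sin(\pi t)\,\sigma(x),\ \cos(\pi t)\big),\qquad \sigma(x)=\frac{x}{\sqrt{1+|x|^2}}.$$
The map $R_g$ in (C1) moves this point by $\sin(\pi t)\,|\sigma(A_gx)-\sigma(x)|$. This tends to zero at the boundary of the ball, because the derivative of $\sigma$ tends to zero at infinity. So $R$ extends by the identity to the boundary sphere, and hence descends to $X$ through Brown's map $\kappa$. In the ball, the curves in (C2) are $\pi$-Lipschitz and end at $(0,-1)$. Since $\kappa$ is uniformly continuous, (C2) holds with $o=\kappa(0,-1)$.
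\end{proof}

\section{Threads}\label{sec:threads}

Fix a cylindrical action $R$. Let $\cG$ be the group of homeomorphisms of $X$ supported in a compact subset of $U$. For $\Phi\in\cG$, write $R^\Phi_g=\Phi R_g\Phi^{-1}$. The letter $S$ always denotes a finite symmetric subset of $\Gamma$ containing $e$.

\begin{definition}\label{def:thread}
A \emph{thread} is a triple $\theta=(x,\tau,u)$, where $x\in\Omega$, $\tau\in(0,1)$ and $u\colon\Gamma\to[0,1]$ has finite non-empty support. Its \emph{domain}, relative to $S$, is $K_\theta=S\cdot\{g: u(g)>0\}$. The thread is \emph{$(\Phi,S,\delta)$-admissible} if, whenever $g\in\Gamma$ and $s\in S$ satisfy $u(sg)\neq u(g)$,
\begin{equation}\label{eq:admissible}
d\big(\Phi(A_gx,t),\Phi(A_gx,t')\big)<\delta\quad\text{for all } t,t'\in[\tau,1] \text{ with } |t-t'|\leqslant|u(sg)-u(g)|.
\end{equation}
\end{definition}

The points $\Phi(A_gx,\tau)$ with $u(g)=1$ form a piece of an orbit of $R^\Phi$. The function $u$ describes how this piece is to be connected to $o$, and $\delta$ will be the cost of the connection. Nothing is required at the sites where $u$ is locally constant. We record two properties.
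\begin{itemize}
\item[(T1)] Condition \eqref{eq:admissible} consists of finitely many strict inequalities on compact sets. Hence it persists under small changes of $x\in\R^{m-1}$ and of $\tau$.
\item[(T2)] For $h\in\Gamma$, the \emph{translate} $\theta h=\big(A_{h^{-1}}x,\ \tau,\ g\mapsto u(gh^{-1})\big)$ has domain $K_\theta h$, and it is admissible if $\theta$ is.
\end{itemize}

\begin{lemma}\label{le:visit}
Given $\Phi\in\cG$, $S$, $\delta>0$ and a non-empty open set $O\subset X$, there are infinitely many $(\Phi,S,\delta)$-admissible threads $(x,\tau,u)$ with $u(e)=1$ and $\Phi(x,\tau)\in O$.
\end{lemma}

\begin{proof}
The set $\Phi(\Omega\times(0,1))$ is dense, so there are infinitely many choices of $(x,\tau)$. By (C2) and the uniform continuity of $\Phi$, there is $N\in\mathbb N$ such that $d(\Phi(x',t),\Phi(x',t'))<\delta$ for all $x'$ whenever $|t-t'|\leqslant1/N$. Take $u(g)=\max\{0,1-|g|_S/N\}$, where $|g|_S$ is the word length, taken to be infinite outside the subgroup generated by $S$. Then $|u(sg)-u(g)|\leqslant 1/N$ for all $s\in S$ and $g\in\Gamma$.
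\end{proof}

\section{Rokhlin castles}\label{sec:castles}

Consider a free measure preserving action of $\Gamma$ on $(Y,\nu)$. Fix a refining sequence $(\cP_n)_n$ of Borel partitions which separates points, with the atoms of $\cP_n$ labelled by distinct elements of $\{1,\dots,2^n\}$.

A \emph{castle} is a finite family of pairs $(Y_j,F_j)$, with $Y_j\subset Y$ Borel and possibly empty, and $F_j\subset\Gamma$ finite, such that the sets $gY_j$, for all $j$ and all $g\in F_j$, are pairwise disjoint. The sets $F_jy$, with $y\in Y_j$, are its \emph{columns}.

We need the Rokhlin lemma of D. Ornstein and B. Weiss \cite{OW} with shapes that do not depend on the action. We include a proof, by the familiar device of a random order.

\begin{lemma}\label{le:rokhlin}
Let $\Gamma$ be amenable, let $L\subset\Gamma$ be finite with $e\in L$, and let $\vep\in(0,1)$. There is a finite set $F\subset\Gamma$ such that every free measure preserving action has a castle $(Y_{F'},F')_{\emptyset\neq F'\subset F}$ with
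$$\nu\{y: Ly\text{ is contained in one column}\}>1-\vep.$$
\end{lemma}

\begin{proof}
By amenability there is a finite set $E$ such that $E_0=\bigcap_{l\in L}El$ satisfies $|E_0|>(1-\vep/2)|EL|$. Put $F=E^{-1}$. Given the action, choose $n$ such that, for all $y$ outside a set of measure less than $\vep/2$, the points of $ELy$ lie in distinct atoms of $\cP_n$. Order the atoms uniformly at random. For each such $y$, the first point of $ELy$ belongs to $E_0y$ with probability $|E_0|/|EL|$. Hence, for some order, the set of such $y$ whose first point is in $E_0y$ has measure greater than $1-\vep$.

Fix this order. For any $y$, let $\zeta(y)$ be the first point of $Ey$, with ties broken by a fixed order on $E$. If $y$ is in the set just described, then $\zeta$ is constant on $Ly$. Moreover $\zeta^{-1}(z)\subset Fz$ for every $z$. The sets $Y_{F'}=\{z:\zeta^{-1}(z)=F'z\}$ define a castle whose columns are the non-empty fibers of $\zeta$.
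\end{proof}

\begin{lemma}\label{le:tower}
If $K\subset\Gamma$ is finite and non-empty and $0<\alpha\leqslant|K|^{-2}$, then there is a Borel set $B$ with $\nu(B)=\alpha$ whose translates $gB$, $g\in K$, are pairwise disjoint.
\end{lemma}

\begin{proof}
Enumerate as $B_1,B_2,\dots$ the sets $\{y\in P: hy\notin P\text{ for all }h\in K^{-1}K\setminus\{e\}\}$, where $P\in\bigcup_n\cP_n$. They cover $Y$, and each has disjoint $K$-translates. Put $B_j'=B_j\setminus K^{-1}K\bigcup_{i<j}B_i'$ and $B'=\bigcup_jB_j'$. Then $B'$ has disjoint $K$-translates and $K^{-1}KB'=Y$, so $\nu(B')\geqslant|K|^{-2}$. Since $\nu$ has no atoms, $B'$ has a subset of measure $\alpha$.
\end{proof}

\section{A $C^0$-perturbation lemma for group actions}\label{sec:perturbation}

The next proposition plays the role that the creation of coherent pseudo-horseshoes has in \cite{CRV}. Each index $c$ stands for a pattern of threads, which is to be followed by a single orbit. The bound in (a) does not depend on the patterns. Item (c) will allow the new orbits to be used as threads in their turn.

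\begin{proposition}\label{prop:perturbation}
Let $\Phi\in\cG$, $S$, $\delta>0$, $\eta>0$ and a finite set $F\subset\Gamma$ be given. Let $(I_c)_{c\in\cC}$ be a finite family of disjoint finite index sets, possibly empty. For each $c$, let $(x_i,\tau_i,u_i)_{i\in I_c}$ be $(\Phi,S,\delta)$-admissible threads whose domains $K_i$, $i\in I_c$, are pairwise disjoint. Then there are $\Psi\in\cG$, $\beta\in(0,1)$ and points $q_c\in\Omega$, in distinct $A$-orbits, such that:
\begin{itemize}
\item[(a)] $d(R^\Psi_sp,R^\Phi_sp)\leqslant2\delta$ for all $s\in S$ and $p\in X$;
\smallskip
\item[(b)] if $i\in I_c$ and $u_i(g)=1$, then $d\big(\Psi(A_gq_c,\beta),\Phi(A_gx_i,\tau_i)\big)<\eta$;
\smallskip
\item[(c)] if $g\in F$ and $u_i(g)=0$ for all $i\in I_c$, then $\mathrm{diam}\,\Psi(\{A_gq_c\}\times[\beta,1])<\eta$.
\end{itemize}
\end{proposition}

\begin{proof}
The set $\Omega$ is residual and orbits are countable. By (T1), we may move the points $x_i$ slightly within $\Omega$, and choose the points $q_c\in\Omega$, so that all these points lie in distinct orbits. For the new $x_i$, the two points compared in (b) will be equal. This gives (b) for the original $x_i$ if the moves are small enough.

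Choose $b<\beta<\beta'$ in $(0,1)$ such that $b>\tau_i$ for all $i$, the map $\Phi$ is the identity on $X_b$, and $\mathrm{diam}\,X_b<\min\{\delta,\eta\}$.

\medskip
\noindent\textbf{Step 1: A braid.} We construct continuous paths $\gamma_i\colon(0,1)\to\R^{m-1}$ such that
\begin{itemize}
\item $\gamma_i(t)=x_i$ for $t\leqslant b$, and $\gamma_i(t)=q_c$ for $t\geqslant\beta$ when $i\in I_c$;
\item for each $t$, the points $A_g\gamma_i(t)$, indexed by the pairs $(i,g)$ with $g\in K_i$, are distinct.
\end{itemize}
The second property holds whenever each $\gamma_i$ is at one of its two endpoints. Indeed, the endpoints are free, and two of them with different indices $i,j$ lie in the same orbit only if both equal the same $q_c$, in which case $K_i\cap K_j=\emptyset$.

Now move the paths one at a time, during successive subintervals of $[b,\beta]$. While $\gamma_i$ moves and each other $\gamma_j$ rests at a point $p_j$, it suffices that $\gamma_i$ stay among the free points and avoid the finite set
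$$Z=\{A_{g^{-1}g'}\,p_j:\ g\in K_i,\ j\neq i,\ g'\in K_j\}.$$
By the previous paragraph its endpoints are not in $Z$, so (C3) provides the path.

\medskip
\noindent\textbf{Step 2: Coherent tubes.} For each $i$ and each $g\in\Gamma$, define a homeomorphism of $U$ by
$$\phi_{i,g}(w,t)=\big(A_g(\gamma_i(t)+w),\,t\big).$$
These charts are coherent, in the sense that
\begin{equation}\label{eq:coherent}
R_s\circ\phi_{i,g}=\phi_{i,sg}.
\end{equation}
For small $r>0$, let $Q_i=\{|w|\leqslant r\}\times[\tau_i-r,\beta']$ and $Q_{i,g}=\phi_{i,g}(Q_i)$. We fix $r$ so small that:
\begin{enumerate}
\item the tubes $Q_{i,g}$, for all $i$ and all $g\in K_i$, are pairwise disjoint;
\item no tube $Q_{j,g'}$ with $u_j(g')>0$ meets a segment $\{A_gq_c\}\times[\beta,1]$ as in item (c);
\item condition \eqref{eq:admissible} holds for $(x_i+w,\tau_i-r,u_i)$ whenever $|w|\leqslant r$.
\end{enumerate}
Property (1) follows from Step 1 and compactness, and (3) from (T1). For (2), let $j\in I_{c'}$. At heights $t\geqslant\beta$ the axis of $Q_{j,g'}$ lies over $A_{g'}q_{c'}$, and this point differs from $A_gq_c$ because $(c',g')\neq(c,g)$.

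\medskip
\noindent\textbf{Step 3: The conjugacy.} Let $\chi_i$ be affine on $[\tau_i-r,\beta]$ and on $[\beta,\beta']$, with $\chi_i(\tau_i-r)=\chi_i(\beta')=0$ and $\chi_i(\beta)=\beta-\tau_i$. Its values lie in $[0,1]$ and its slopes are smaller than $1$. So, for $v\in[0,1]$,
$$\rho_{i,v}(w,t)=\Big(w,\ t-v\Big(1-\frac{|w|}{r}\Big)\chi_i(t)\Big)$$
is a homeomorphism of $Q_i$ which fixes its boundary. Moreover $\rho_{i,0}$ is the identity and $\rho_{i,1}(0,\beta)=(0,\tau_i)$. Define $H\in\cG$ by
$$H=\phi_{i,g}\circ\rho_{i,u_i(g)}\circ\phi_{i,g}^{-1}\quad\text{on }Q_{i,g},\quad g\in K_i,$$
and as the identity elsewhere. Put $\Psi=\Phi\circ H$.

If $i\in I_c$ and $u_i(g)=1$, then $H(A_gq_c,\beta)=\phi_{i,g}(0,\tau_i)=(A_gx_i,\tau_i)$, which proves (b). The segments in (c) lie in $X_b$ and, by (2), are fixed pointwise by $H$. This proves (c).

\medskip
\noindent\textbf{Step 4: The size of the perturbation.} Fix $s\in S$. Item (a) amounts to
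\begin{equation}\label{eq:size}
d\big(\Phi HR_sH^{-1}p,\ \Phi R_sp\big)\leqslant2\delta\qquad\forall\,p\in X.
\end{equation}
Suppose first that $p$ lies in no tube $Q_{i,g}$ for which $u_i(g)>0$ or $u_i(sg)>0$. By \eqref{eq:coherent}, $H$ then fixes both $p$ and $R_sp$, and the left side vanishes.

Otherwise $p$ lies in such a tube $Q_{i,g}$. Both $g$ and $sg$ belong to $K_i$, since $S$ is symmetric and contains $e$. Write $H^{-1}p=\phi_{i,g}(w,t_0)$. By \eqref{eq:coherent},
$$R_sp=\phi_{i,sg}\big(\rho_{i,u_i(g)}(w,t_0)\big),\qquad HR_sH^{-1}p=\phi_{i,sg}\big(\rho_{i,u_i(sg)}(w,t_0)\big).$$
These points coincide if $u_i(sg)=u_i(g)$. If not, they are, in some order, $\phi_{i,sg}(w,t)$ and $\phi_{i,sg}(w,t')$ with $0\leqslant t'-t\leqslant|u_i(sg)-u_i(g)|$. When $t'\leqslant b$, both lie over $A_{sg}(x_i+w)$. Their images under $\Phi$ are then less than $\delta$ apart, by (3) applied to the pair $(sg,s^{-1})$. When $t\geqslant b$, both lie in $X_b$, and the same bound holds. When $t<b<t'$, we insert the point $\phi_{i,sg}(w,b)$ and add the two bounds. This proves \eqref{eq:size}.
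\end{proof}

\begin{remark}
The restriction $m\geqslant3$ comes from Step 1. On a surface the paths would move in a line, and could not pass one another.
\end{remark}

\section{Proof of Theorem~\ref{thm:A}}

By Lemma~\ref{le:orderable}, the first assertion is a consequence of the next proposition. The second follows by conjugating with a homeomorphism given by the Oxtoby--Ulam theorem.

\begin{proposition}\label{prop:universal}
If $\Gamma$ is amenable and has a cylindrical action $R$ on $X$, then it has a fully universal action on $X$.
\end{proposition}

\begin{proof}
Fix finite symmetric sets $e\in S_1\subset S_2\subset\cdots$ whose union is $\Gamma$, and a basis $(O_n)_{n\geqslant1}$ of non-empty open subsets of $X$.

\medskip
\noindent\textbf{Step 1: The action.} We construct maps $\Phi_n\in\cG$ and finite sets $\Theta_n$ of $(\Phi_n,S_n,2^{-n})$-admissible threads, whose domains are taken relative to $S_n$. Each $\Theta_n$ contains a distinguished thread $\theta_n^*=(x_n^*,\tau_n^*,u_n^*)$ with $u_n^*(e)=1$ and $\Phi_n(x_n^*,\tau_n^*)\in O_n$. We start with $\Phi_1=\mathrm{id}$, with $\Theta_1=\{\theta_1^*\}$ given by Lemma~\ref{le:visit}, and with $\vep_0=1$.

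Given $\Phi_n$ and $\Theta_n$, put
$$k_n=\max_{\theta\in\Theta_n}|K_\theta|,\qquad \alpha_n=\frac{\vep_{n-1}}{k_n^2},\qquad\vep_n=\frac{\alpha_n}{8},\qquad L_n=\bigcup_{\theta\in\Theta_n}K_\theta K_\theta^{-1}.$$
Consider the finite subset of $U$
$$V_n=\{\Phi_n(A_gx,\tau):\ (x,\tau,u)\in\Theta_n,\ u(g)=1\}.$$
Choose $r_n\in(0,1)$ such that the closed balls of radius $r_n$ centered at the points of $V_n$ are pairwise disjoint and contained in $U$, and the one centered at $\Phi_n(x_n^*,\tau_n^*)$ is contained in $O_n$. Put $\eta_n=2^{-n-1}\min_{j\leqslant n}r_j$. Once all stages are built, these choices give
\begin{equation}\label{eq:sums}
\sum_{j\geqslant n}2\vep_j\leqslant4\vep_n=\frac{\alpha_n}{2}\qquad\text{and}\qquad\sum_{j\geqslant n}\eta_j\leqslant r_n.
\end{equation}

Let $F_n$ be the set given by Lemma~\ref{le:rokhlin} for $L=S_{n+1}^2L_n$ and $\vep=\vep_n$. For $F'\subset F_n$ and $j=1,2$, write $F'^{(j)}=\{g: S_{n+1}^jg\subset F'\}$. A \emph{pattern} is a triple $c=(F_c,I_c,\ell_c)$, where
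\begin{itemize}
\item $F_c\subset F_n$ and $F_c^{(1)}\neq\emptyset$;
\item $I_c$ is a set of pairs $(\theta,h)\in\Theta_n\times\Gamma$ for which the sets $K_\theta h$ are pairwise disjoint and contained in $F_c^{(2)}$;
\item $\ell_c$ is a map from $F_c$ to $\{1,\dots,2^n\}$.
\end{itemize}
There are finitely many patterns. Apply Proposition~\ref{prop:perturbation} to $\Phi_n$, $S_n$, $\delta=2^{-n}$, $\eta=\eta_n$, $F=F_n$ and the family of all patterns, where the threads of $c$ are the translates $\theta h$ with $(\theta,h)\in I_c$. (The index sets of different patterns are regarded as disjoint.) We obtain $\Phi_{n+1}=\Psi$, a height $\beta_n$ and points $q_c$.

For each pattern, define the thread
$$\theta_c=\big(q_c,\ \beta_n,\ \mathbf 1_{F_c^{(1)}}\big).$$
Its domain $S_{n+1}F_c^{(1)}$ is contained in $F_c$. If $s\in S_{n+1}$ and exactly one of $g$ and $sg$ belongs to $F_c^{(1)}$, then $g\in F_c\setminus F_c^{(2)}$, so item (c) of Proposition~\ref{prop:perturbation} applies to $g$. Since $\eta_n\leqslant2^{-n-1}$, the thread $\theta_c$ is $(\Phi_{n+1},S_{n+1},2^{-n-1})$-admissible. Let $\Theta_{n+1}$ consist of all the threads $\theta_c$ and one further thread $\theta_{n+1}^*$, given by Lemma~\ref{le:visit}. This completes the induction.

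By item (a) of Proposition~\ref{prop:perturbation}, for each $g\in\Gamma$ the maps $R_g^{\Phi_n}$ converge uniformly to a continuous map $T_g$. In the limit $T_gT_h=T_{gh}$ and $T_e=\mathrm{id}$, so $T$ is an action by homeomorphisms. No measure preserving action has been used so far.

\medskip
\noindent\textbf{Step 2: Coding a measure preserving action.} Let $\Gamma$ act freely on $(Y,\nu)$, preserving $\nu$, and take partitions $\cP_n$ as in Section~\ref{sec:castles}. We will construct castles $(Y^n_\theta,K_\theta)_{\theta\in\Theta_n}$ with $\nu(Y^n_{\theta_n^*})=\alpha_n$. Such a castle determines a set $G_n\subset Y$ and a map $\pi_n\colon G_n\to V_n$. Namely, $G_n$ consists of the points $gy$ with $y\in Y^n_\theta$, $\theta=(x,\tau,u)$ and $u(g)=1$, and
$$\pi_n(gy)=\Phi_n(A_gx,\tau).$$
For such a point and $s\in S_n$ we have $sg\in K_\theta$, so $sgy$ lies in the same column. Therefore
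\begin{equation}\label{eq:equivariant}
\pi_n(sz)=R^{\Phi_n}_s\,\pi_n(z)\qquad\text{whenever } s\in S_n\text{ and } z,sz\in G_n.
\end{equation}

\noindent\textbf{Claim}: \emph{The castles may be chosen together with Borel sets $N_n$, with $\nu(N_n)\leqslant2\vep_n$, so that:
\begin{enumerate}
\item $Y\setminus N_n\subset G_{n+1}$;
\item two points of $Y\setminus N_n$ with the same image under $\pi_{n+1}$ lie in the same atom of $\cP_n$;
\item $d(\pi_{n+1}(z),\pi_n(z))<\eta_n$ for all $z\in G_n\setminus N_n$.
\end{enumerate}}

\smallskip
The first castle is given by Lemma~\ref{le:tower}. Suppose that the $n$th has been built. Let $(Y_{F'},F')_{\emptyset\neq F'\subset F_n}$ be the castle of Lemma~\ref{le:rokhlin}, and let $Y'$ be the set of points $z$ such that $S_{n+1}^2L_nz$ lies in one of its columns. Thus $\nu(Y')>1-\vep_n$.

To a point $y\in Y_{F'}$, where $F'^{(1)}\neq\emptyset$, associate the triple $c$ given by
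$$F_c=F',\qquad I_c=\{(\theta,h):\ hy\in Y^n_\theta,\ K_\theta h\subset F'^{(2)}\},\qquad \ell_c(g)=\text{the label of }\cP_n(gy).$$
This is a pattern. Indeed, suppose that $(\theta,h),(\theta',h')\in I_c$ and $gh=g'h'$ with $g\in K_\theta$ and $g'\in K_{\theta'}$. Then $ghy\in gY^n_\theta\cap g'Y^n_{\theta'}$, so $\theta=\theta'$, $g=g'$ and $h=h'$. Let $B_c$ be the set of points of $Y_{F_c}$ with pattern $c$. Since $K_{\theta_c}\subset F_c$, the pairs $(B_c,K_{\theta_c})$ form a castle.

It remains to make room for the distinguished thread, whose domain we denote by $K^*$. By Lemma~\ref{le:tower}, there is a set $B^*$ of measure $\alpha_{n+1}$ with disjoint $K^*$-translates. Delete from the castle $(B_c,K_{\theta_c})_c$ every column that meets $K^*B^*$. Columns have at most $k_{n+1}$ points and $\nu$ is invariant, so the union of the deleted columns has measure at most
$$k_{n+1}\,\nu(K^*B^*)\leqslant k_{n+1}^2\alpha_{n+1}=\vep_n.$$
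Let $Y^{n+1}_{\theta_c}$ be what remains of $B_c$, and put $Y^{n+1}_{\theta_{n+1}^*}=B^*$. Let $N_n$ be the union of $Y\setminus Y'$ and the deleted columns.

Take $z\notin N_n$. There are a pattern $c$ and a point $y\in B_c$ with $S_{n+1}^2L_nz\subset F_cy$. By freeness, $z=gy$ with $L_ng\subset F_c^{(2)}$. In particular $g\in F_c^{(1)}$. The column of $z$ was not deleted, so $z\in G_{n+1}$ and
$$\pi_{n+1}(z)=\Phi_{n+1}(A_gq_c,\beta_n).$$
The points $q_c$ are free and lie in distinct orbits. Hence this value determines $c$ and $g$, and therefore the label $\ell_c(g)$ of $\cP_n(z)$. This proves (1) and (2).

Suppose moreover that $z\in G_n$, say $z=g_0y_0$ with $y_0\in Y^n_\theta$, $\theta=(x,\tau,u)$ and $u(g_0)=1$. Put $h=g_0^{-1}g$. Then $hy=y_0$ and $K_\theta h\subset L_ng\subset F_c^{(2)}$, so $(\theta,h)\in I_c$. As $u(gh^{-1})=1$, item (b) of Proposition~\ref{prop:perturbation}, applied to the thread $\theta h$, shows that $\pi_{n+1}(z)$ is less than $\eta_n$ away from
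$$\Phi_n(A_gA_{h^{-1}}x,\tau)=\Phi_n(A_{g_0}x,\tau)=\pi_n(z).$$
This proves (3), and the claim.

\medskip
\noindent\textbf{Step 3: The isomorphism.} Put $Z_n=G_n\setminus\bigcup_{j\geqslant n}N_j$. By (1), these sets increase and $Z_{n+1}\supset Y\setminus\bigcup_{j\geqslant n}N_j$. So their union $Z_\infty$ has full measure. By (3) and \eqref{eq:sums}, the maps $\pi_j$ converge on $Z_\infty$ to a Borel map $\pi$, and
\begin{equation}\label{eq:close}
d(\pi(z),\pi_n(z))\leqslant r_n\qquad\forall\,z\in Z_n.
\end{equation}
In particular $\pi$ takes its values in $U$. From \eqref{eq:equivariant} and the uniform convergence of $R_g^{\Phi_n}$, we get $\pi(gz)=T_g\pi(z)$ whenever $z,gz\in Z_\infty$.

Let $z\neq z'$ be points of $Z_\infty$. For large $n$, they belong to $Z_n$ and to different atoms of $\cP_n$. By (2), $\pi_{n+1}(z)$ and $\pi_{n+1}(z')$ are distinct points of $V_{n+1}$. Then \eqref{eq:close} and the choice of $r_{n+1}$ give $\pi(z)\neq\pi(z')$. An injective Borel map between standard Borel spaces is a Borel isomorphism onto its image. Hence $\pi$ is an isomorphism between the action on $(Y,\nu)$ and $(X,\mu,T)$, where $\mu=\pi_*\nu$.

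Finally, $\mu$ has no atoms, and $\mu(\partial X)=0$ because $\mu(U)=1$. On $Y^n_{\theta_n^*}\subset G_n$ the map $\pi_n$ equals $\Phi_n(x_n^*,\tau_n^*)$. So \eqref{eq:close} and \eqref{eq:sums} yield
$$\mu(O_n)\geqslant\nu\big(Y^n_{\theta_n^*}\cap Z_n\big)\geqslant\frac{\alpha_n}{2}>0\qquad\forall\,n.$$
Thus $\mu$ is good, and $T$ is fully universal.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}

Lemma~\ref{le:sphere} and Proposition~\ref{prop:universal} show that (i) implies (iii), on $\mathbb S^m$ for each $m\geqslant2D+1$. The Bernoulli action on $([0,1],\mathrm{Leb})^\Gamma$ is free, so (iii) implies (ii) by the Oxtoby--Ulam theorem.

Assume (ii), with an action $T$ on $\mathbb S^m$. For $g\neq e$, the fixed set of $T_g$ has zero volume, and hence empty interior. The radial extension $a_g(tp)=t\,T_gp$, for $t\geqslant0$ and $p\in\mathbb S^m$, is then a topologically free action on $\R^{m+1}$. This is (i). \qed

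\section{Proof of Theorem~\ref{thm:C}}

We follow the two-scale count and the Baire argument of \cite{CRV}. Given $\alpha\in(0,1)$ and $j\in\mathbb N$, let $\mathcal O(\alpha,j)$ be the interior of the set of $f\in\mathrm{Homeo}(X)$ such that
$$h(fTf^{-1},\vep)>\alpha\,m\,|\log\vep|\quad\text{for some }\vep<1/j.$$
It suffices to prove that these sets are dense, and to intersect them over all $j$ and all rational $\alpha$. Conjugates of $T$ are fully universal too. So we only need to find, for each $\delta>0$, an element of $\mathcal O(\alpha,j)$ which moves every point by less than $\delta$.

Let $\mu$ be an invariant measure for which $T$ is isomorphic to the Bernoulli action on $([0,1],\mathrm{Leb})^{\Z^k}$, and put $\xi=(1-\alpha)/4$. We use the following observation twice. Finitely many disjoint Borel sets, each inside the domain of a chart, can be covered up to arbitrarily small $\mu$-measure by finite families of small closed cubes of the respective charts, with all cubes pairwise disjoint. To see this, pass to compact subsets, cover them using fine grids whose faces are $\mu$-null, and shrink the cubes slightly.

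First choose disjoint closed cubes $Q_1,\dots,Q_a$ of smooth charts, of diameter less than $\delta$, whose interiors have total measure greater than $1-\xi$. There is $c>0$ such that, for every small $\vep$, the interior of each $Q_i$ contains $N=\lfloor c\,\vep^{-m}\rfloor$ balls $B_{i,1},\dots,B_{i,N}$, with all $aN$ balls more than $3\vep$ apart.

Let $\cP=\{P_1,\dots,P_N\}$ be a partition into sets of equal measure whose translates are independent, so that $h_\mu(T,\cP)=\log N$. Applying the observation to the sets $P_l\cap\mathrm{int}\,Q_i$, we find disjoint sets $C_1,\dots,C_N$, each a finite union of disjoint closed cubes in $\bigcup_i\mathrm{int}\,Q_i$, such that
$$\sum_{l=1}^N\mu(P_l\cap C_l)>1-2\xi.$$
Let $\mathcal Q$ be the partition formed by the sets $C_l$ and the complement of their union. By Fano's inequality,
$$h_\mu(T,\mathcal Q)\geqslant\log N-H_\mu(\cP\mid\mathcal Q)\geqslant(1-2\xi)\log N-\log2.$$

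There is a homeomorphism $f$, supported in $\bigcup_iQ_i$ and preserving each $Q_i$, with $f(C_l\cap Q_i)\subset B_{i,l}$ for all $i$ and $l$. One first contracts the small cubes towards their centers, and then moves the finitely many centers into the required balls, which is possible because $m\geqslant2$. This map moves every point by less than $\delta$.

For every $f'$ close to $f$, the sets $f'(C_l)$ are more than $2\vep$ apart. So a closed ball of radius $\vep$ meets at most two atoms of $f'(\mathcal Q)$. A maximal separated set is spanning, so the join of the translates of $f'(\mathcal Q)$ over $\{0,\dots,n-1\}^k$ has at most $2^{n^k}s(f'Tf'^{-1},n,\vep)$ non-empty atoms. Therefore
$$h(f'Tf'^{-1},\vep)\geqslant(1-2\xi)\log\lfloor c\,\vep^{-m}\rfloor-2\log2.$$
Since $1-2\xi>\alpha$, the right side exceeds $\alpha\,m\,|\log\vep|$ if $\vep<1/j$ was chosen small enough. Hence $f\in\mathcal O(\alpha,j)$. \qed

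\end{document}
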